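\documentclass[a4paper,11pt,reqno]{article}
\usepackage[plain]{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}[thm]{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sect}[thm]{}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ev}{ev}
\newcommand{\pic}{\pi_1^{\rm cond}}
\newcommand{\PP}{\mathbb{P}}

\title{Rational Points from Sections of Condensed Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract.}
We show that every section of the condensed fundamental group of a projective variety over a $p$-adic field determines a canonical rational point. More generally, every Galois compatible map of condensed homotopy types from a normal variety to a projective variety determines a morphism.
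\end{quotation}

\section{Introduction}

\noindent{\bf Background.}
A rational point of a geometrically connected variety $X$ over a field $k$ splits the map $\pi_1(X,\bar x)\to G_k$ from the \'etale fundamental group to the absolute Galois group. Grothendieck's section conjecture asserts that all splittings arise in this way if $X$ is a smooth projective curve of genus $\geq2$ over a number field. It is open. Over $p$-adic fields, the birational version is due to Koenigsmann \cite{Koe05}. It was extended to higher dimension by Stix \cite{Sti13} and Pop \cite{Pop17}, and to localizations of curves by L\"udtke \cite{Lud20}. A proof of the $p$-adic section conjecture for curves appeared recently in \cite{OAI26}. It implies that cycle classes of sections are algebraic, which completes the results of \cite{EW09} and \cite{Sch16}.

\bigskip
\noindent{\bf The problem of detecting rational points.}
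For general varieties the \'etale fundamental group is too small, as a conic without rational points shows. One may replace sections by \emph{homotopy rational points}, i.e., splittings of the \'etale homotopy type over $BG_k$. These are the main tool of J.~Schmidt in \cite{Sch16}. They do not detect rational points either: every Brauer--Severi variety of $p$-primary period over a $p$-adic field has one (see \cite{Sch15}).

The pro-\'etale topology provides a finer invariant, the \emph{condensed homotopy type} $\Pi(X)$, with fundamental group $\pic(X,\bar x)$. It was defined by Barwick, Glasman and Haine in \cite{BGH18} and studied by Haine, Holzschuh, Lara, Mair, Martini and Wolf in \cite{HHL25}. For normal $X$, the quasiseparated quotient of $\pic(X,\bar x)$ is just $\pi_1(X,\bar x)$. We show that what is lost in this quotient suffices to detect rational points on \emph{all} projective varieties:

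\begin{mainthm}\label{main A}
Let $X$ be a geometrically connected projective scheme over a $p$-adic field $k$. The following are equivalent:
\begin{enumerate}[\rm (i)]
\item $X$ has a $k$-rational point.
\item The map $\Pi(X)\to BG_k$ has a section.
\item The map of condensed groups $\pic(X,\bar x)\to G_k$ has a section.
\end{enumerate}
More precisely, each section $\sigma$ as in {\rm(ii)} or {\rm(iii)} determines a point $r(\sigma)\in X(k)$, naturally in $(X,\sigma)$, and the section of a rational point $x$ determines $x$. A section of $\pi_1(X,\bar x)\to G_k$ comes from a rational point if and only if it lifts to $\pic(X,\bar x)$.
\end{mainthm}

No smoothness, hyperbolicity or $K(\pi,1)$-property is required. There is a version for arbitrary maps, too. Write $[-,-]_k$ for homotopy classes of maps over $BG_k$.

\begin{mainthm}\label{main B}
Let $Y$ be a normal variety and $X$ a projective scheme over a $p$-adic field $k$. Then the map $\Hom_k(Y,X)\to[\Pi(Y),\Pi(X)]_k$ has a natural retraction
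\[
r\colon[\Pi(Y),\Pi(X)]_k\longrightarrow\Hom_k(Y,X).
\]
On normal projective varieties, $r$ is compatible with composition. In particular, two such varieties are isomorphic if their condensed homotopy types are equivalent over $BG_k$.
\end{mainthm}

The formulation by a retraction follows A.~Schmidt and Stix \cite{SS16}. They treat isomorphisms of \'etale homotopy types of smooth subvarieties of products of hyperbolic curves over finitely generated fields. Unlike in Mochizuki's theorem \cite{Moc99}, our maps need not be open on fundamental groups. Arbitrary varieties have been reconstructed from their \'etale \emph{topoi} in \cite{CHW24} and \cite{CS24}. A topos remembers the points of the scheme, and the morphisms considered there are required to preserve closed points. In $\Pi(X)$ all specializations have been inverted, so the points have to be found first.

Two questions are left open. We do not know whether $r$ is injective on conjugacy classes of sections. Over number fields we obtain Thm.~\ref{main A} only as a consequence of the section conjecture for curves (see Rem.~\ref{rem: number fields}).

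\bigskip
\noindent{\bf The construction of the rational point.}
An element of $\pic(X,\bar x)$ is a finite zigzag of specializations. A relation between such elements again involves only finitely many points of $X$. For a homomorphism from a profinite group, these points vary continuously in the constructible topology, and so they are constant over some open set. Using the group law, we deduce that the homomorphism is realized by one into the \emph{profinite} fundamental group of a semi-local scheme of $X$ (Thm.~\ref{thm: realization}). This is the main new step. It is in the spirit of Pettis' automatic continuity theorem \cite{Pet50} and uses Gleason's irreducible covers \cite{Gle58}.

Next, we extend the section conjecture from semi-local curves to semi-local schemes of any dimension (Thm.~\ref{thm: semi-local}), by showing that the Kummer character of a section is additive. This gives $r$ on points. That the resulting maps on points are algebraic follows from the $p$-adic Hodge theory of abelian varieties, by a variant of Mochizuki's use of differential forms in \cite{Moc99}.

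\bigskip
\noindent{\bf Notation.}
Throughout, $k$ is a finite extension of $\mathbb Q_p$ with algebraic closure $\bar k$, and $k'\subseteq\bar k$ denotes a finite extension of $k$. Varieties are integral, separated and of finite type. Geometric points of $k$-schemes are taken over $\bar k$, and a path between two of them is \emph{geometric} if its image in $G_k$ is trivial. The fundamental group of a disconnected scheme is that of the component of the base point. Maps between profinite sets are continuous, and a \emph{cover} is a surjective such map.

\section{Preliminaries}

In this section and the next, $X$ is any Noetherian scheme with a geometric point $\bar x$.

\subsection*{The condensed homotopy type.}
We recall the description from \cite[Sect.~3]{HHL25}.

\begin{sect}\label{para: families}
Let $S$ be a profinite set. A \emph{family of points} of $X$ over $S$ is a coherent morphism from the topos of sheaves on $S$ to the \'etale topos of $X$. Equivalently, it is an exact functor $P$ from constructible sheaves of sets on $X$ to finite locally constant sheaves on $S$. These functors and their natural transformations form a category $\Gal(X)(S)$, contravariant in $S$ and covariant in $X$.

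For $s\in S$, the stalk $P_s$ is the stalk functor of a geometric point over some $|P|(s)\in X$. If $U\subseteq X$ is open, then $|P|^{-1}(U)=P(U)$ is open and closed in $S$. We say that $P$ is \emph{supported} in $Z\subseteq X$ if $|P|(S)\subseteq Z$.

For two families $P$ and $P'$, the pairs $(s,\,P_s\to P'_s)$ form a profinite set over $S$. Indeed, they form a closed subset of the product over $S$ of the finite covering spaces $\underline{\Hom}(P(F),P'(F))$. Its continuous sections are the morphisms $P\to P'$. Hence, if finitely many morphisms between given families, subject to commutativity conditions, can be found at each $s\in S$, then they can be found over a cover of $S$.
\end{sect}

\begin{sect}\label{para: loops}
For extremally disconnected $S$, the space $\Pi(X)(S)$ is the classifying space of $\Gal(X)(S)$, and $\pic(X,\bar x)(S)$ is its fundamental group at the constant family $\bar x$.

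Call a finite zigzag in $\Gal(X)(S)$ from $\bar x$ to $\bar x$ a \emph{loop over} $S$. A loop $w$ over any profinite set $S$ has a class $[w]\colon S\to\pic(X,\bar x)$. If $S$ is extremally disconnected, every map $S\to\pic(X,\bar x)$ is the class of a loop. In this case two loops have the same class if and only if they are joined by a finite chain of \emph{elementary moves}: composing two arrows, cancelling an arrow against its formal inverse, deleting an identity, and the reverse operations. Every profinite set has an extremally disconnected cover.
\end{sect}

\begin{sect}\label{para: base points}
For a field $K$ we have $\Pi(\Spec K)=BG_K$. If $\mathcal O$ is a henselian local ring with residue field $K$, then $\Pi(\Spec K)\to\Pi(\Spec\mathcal O)$ is an equivalence.

Suppose $X$ is a $k$-scheme and $G\to G_k$ is a homomorphism of profinite groups. A map $BG\to\Pi(X)$ over $BG_k$ sends the base point to a geometric point $\bar x$, up to homotopy. It thus induces a homomorphism $G\to\pic(X,\bar x)$ over $G_k$. This is well defined up to transport along a zigzag in $\Gal(X)(*)$ with trivial image in $G_k$.
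\end{sect}

\subsection*{Semi-local monodromy.}

\begin{sect}\label{para: semi-local}
Let $Z\subseteq X$ be a non-empty finite set of points, not necessarily closed. Let $X_Z$ be the pro-system of open neighbourhoods of $Z$. If $X$ is projective over a field, we identify $X_Z$ with its limit, the spectrum of the semi-local ring $\mathcal O_{X,Z}$. For $\bar x$ in $X_Z$ we have the profinite group
\[
\pi_1(X_Z)=\lim_{U\supseteq Z}\pi_1(U,\bar x).
\]
To \emph{enlarge} $Z$ means to compose with $\pi_1(X_Z)\to\pi_1(X_{Z'})$ for a finite set $Z'\supseteq Z$.
\end{sect}

\begin{sect}\label{para: monodromy}
A finite \'etale cover $W$ of an open $U\supseteq Z$ represents a constructible sheaf on $X$ which is locally constant on $U$. Morphisms between points of the \'etale topos are specializations (see \cite[VIII 7.9]{SGA4}). So every morphism $P\to P'$ of families supported in $U$ is an isomorphism on $W$. A loop $w$ over $S$ whose vertices are supported in $Z$ therefore acts on $W_{\bar x}\times S$, naturally in $W$. This defines its \emph{monodromy}
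\[
m_w\colon S\longrightarrow\pi_1(X_Z).
\]
It is multiplicative in $w$ and natural in $S$ and $(X,Z)$. It is unchanged by elementary moves whose vertices are supported in $Z$. Using only $U=X$, with no condition on the support, we get the canonical map $\pic(X,\bar x)\to\pi_1(X,\bar x)$.
\end{sect}

\subsection*{Irreducible covers.}

\begin{sect}\label{para: irreducible}
A cover $q\colon S\to V$ is \emph{irreducible} if no proper closed subset of $S$ maps onto $V$. By Zorn's Lemma and compactness, every cover becomes irreducible on a suitable closed subset. If $q$ is irreducible and $O\subseteq S$ is open and non-empty, then
\[
O^\sharp:=V\setminus q(S\setminus O)
\]
is open and non-empty, and $q^{-1}(O^\sharp)\subseteq O$. In particular, preimages of dense sets are dense.
\end{sect}

\begin{lem}\label{lem: constant}
Let $q\colon S\to V$ be a cover with $V\neq\emptyset$, and let $P_1,\dots,P_n$ be families of points over $S$. Then there is a closed subset $S'\subseteq S$ on which all $|P_i|$ are constant and such that $q(S')$ has non-empty interior.
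\end{lem}

\begin{proof}
We may assume that $q$ is irreducible. As $X$ is Noetherian, the image of $(|P_1|,\dots,|P_n|)$ contains an element $(z_1,\dots,z_n)$ which does not specialize componentwise to any other element of the image. Its preimage $S'$ equals $\bigcap_i|P_i|^{-1}(\overline{\{z_i\}})$, which is open and closed by \ref{para: families}. Hence $q(S')$ contains the non-empty open set $(S')^\sharp$.
\end{proof}

\section{The semi-local realization of a homomorphism}

In this section we pass from condensed to profinite fundamental groups.

\begin{defin}
Let $V$ be a profinite set and $\alpha\colon V\to\pic(X,\bar x)$ a map. A map $\lambda\colon V\to\pi_1(X_Z)$ \emph{realizes} $\alpha$ if there are a cover $q\colon S\to V$ and a loop $w$ over $S$, supported in $Z$, with $[w]=\alpha q$ and $m_w=\lambda q$.
\end{defin}

\begin{sect}\label{para: formal}
Realizations are stable under products, inverses, precomposition with maps of profinite sets, enlarging $Z$, change of base point along a zigzag, and morphisms of schemes. The property of being a realization can be checked on a cover of $V$, and on the parts of a finite open partition of $V$. For the latter, pad the zigzags with identities so that they have the same shape. If $\lambda$ realizes $\alpha$, then both induce the same map to $\pi_1(X,\bar x)$.
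\end{sect}

\begin{lem}\label{lem: unique}
Suppose $\lambda,\lambda'\colon V\to\pi_1(X_Z)$ realize the same map. Assume that $V$ is finite, or that $V$ is a profinite group and $\lambda,\lambda'$ are homomorphisms. Then $\lambda=\lambda'$ after enlarging $Z$.
\end{lem}

\begin{proof}
Over a common extremally disconnected cover $T\to V$, the two loops are joined by a chain of elementary moves. It involves finitely many families of points. Restricting the chain to one point of $T$, we can achieve $\lambda(v)=\lambda'(v)$ for any given $v$ by enlarging $Z$. This settles the first case.

In the second case, apply Lem.~\ref{lem: constant} to the vertices of the chain. After enlarging $Z$, we get $\lambda=\lambda'$ on a non-empty open set. So the equalizer is an open subgroup, and it remains to treat finitely many coset representatives.
\end{proof}

\begin{thm}\label{thm: realization}
Let $G$ be a profinite group and $\sigma\colon G\to\pic(X,\bar x)$ a homomorphism. Then $\sigma$ is realized by a homomorphism $\rho\colon G\to\pi_1(X_Z)$ for some finite $Z\subseteq X$. It is unique up to enlarging $Z$.
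\end{thm}

\begin{proof}
Uniqueness is Lem.~\ref{lem: unique}. We construct $\rho$ in four steps.

\smallskip
\emph{Step 1: A loop with finite support.}
Represent $\sigma$ by a loop over an extremally disconnected cover of $G$. By Lem.~\ref{lem: constant}, the restriction of $\sigma$ to some coset of an open subgroup is represented, over a cover of this coset, by a loop with finite support. Multiplying by constant loops gives the same for the finitely many other cosets. We obtain a cover $q\colon S\to G$ and a loop $w$, supported in a finite set $Z$, with $[w]=\sigma q$. Shrinking $S$, we may assume that $q$ is irreducible.

\smallskip
\emph{Step 2: Multiplicativity over an open set.}
Let $T$ be an extremally disconnected cover of
\[
\{(s_1,s_2,s_3)\in S^3\mid q(s_1)q(s_2)=q(s_3)\}.
\]
It covers $G\times G$ via $(q(s_1),q(s_2))$. Let $w_1,w_2,w_3$ be the three pullbacks of $w$ to $T$. The loops $w_1w_2$ and $w_3$ have the same class, so they are joined by a chain of elementary moves. Apply Lem.~\ref{lem: constant} to its vertices and enlarge $Z$. We get an open normal subgroup $H\subseteq G$ and cosets $V_1,V_2$ of $H$ with the following property. For all $(a,b)\in V_1\times V_2$ there are $s_1,s_2,s_3\in S$ over $a,b,ab$ with
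\begin{equation}\label{eq: some lifts}
m_w(s_1)\,m_w(s_2)=m_w(s_3).
\end{equation}
Put $V_3=V_1V_2$.

\smallskip
\emph{Step 3: Descent of the monodromy.}
We claim that $m_w$ is constant on the fibres of $q$ over $V_1\cup V_2\cup V_3$. It suffices to prove this for the composition $m\colon S\to\Gamma$ of $m_w$ with any finite quotient map. Set
\[
\Omega=\bigcup_{\gamma\in\Gamma}m^{-1}(\gamma)^\sharp .
\]
This open set is dense in $G$. Indeed, if $V\subseteq G$ is open and non-empty, some $O=q^{-1}(V)\cap m^{-1}(\gamma)$ is non-empty, and $O^\sharp\subseteq V\cap\Omega$. Over $\Omega$ we have $m=\varphi q$ for a locally constant map $\varphi\colon\Omega\to\Gamma$. By \eqref{eq: some lifts},
\[
\varphi(a)\varphi(b)=\varphi(ab)\qquad\text{for }(a,b)\in V_1\times V_2\text{ with }a,b,ab\in\Omega .
\]
Let $c\in V_3$ be arbitrary. Two dense open subsets of $V_1$ meet, so there is an $a\in V_1\cap\Omega$ with $a^{-1}c\in\Omega$. For a small open neighbourhood $N$ of $c$, the value $\varphi(c')=\varphi(a)\varphi(a^{-1}c')$ is then independent of $c'\in N\cap\Omega$. By \ref{para: irreducible}, $q^{-1}(N\cap\Omega)$ is dense in $q^{-1}(N)$. Hence $m$ is constant on $q^{-1}(N)$. For points of $V_1$ and $V_2$, argue in the same way with $\varphi(a')=\varphi(a'b)\varphi(b)^{-1}$ and $\varphi(b')=\varphi(a)^{-1}\varphi(ab')$. This proves the claim.

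So $m_w$ descends to continuous maps $\lambda_i\colon V_i\to\pi_1(X_Z)$ realizing $\sigma|_{V_i}$. By \eqref{eq: some lifts}, we have $\lambda_1(a)\lambda_2(b)=\lambda_3(ab)$ on all of $V_1\times V_2$. Fix $b_0\in V_2$ and put
\[
\rho_0(h)=\lambda_2(b_0)^{-1}\lambda_2(b_0h)\qquad(h\in H).
\]
Then $\lambda_3(ch)=\lambda_3(c)\rho_0(h)$ for all $c\in V_3$. Thus $\rho_0$ is a homomorphism. It realizes $\sigma|_H$ by \ref{para: formal}.

\smallskip
\emph{Step 4: Extension to $G$.}
Let $g_1,\dots,g_n$ represent $G/H$. Enlarging $Z$, choose $t_i\in\pi_1(X_Z)$ realizing $\sigma(g_i)$. Then $\rho(g_ih):=t_i\rho_0(h)$ defines a continuous map realizing $\sigma$. It is a homomorphism provided that
\[
t_i^{-1}\rho_0(h)t_i=\rho_0(g_i^{-1}hg_i)\qquad\text{and}\qquad t_it_j=\rho(g_ig_j)
\]
for all $i,j$ and $h\in H$. The first identity compares two homomorphisms on $H$ realizing the same map. The second compares two realizations of one element. By Lem.~\ref{lem: unique}, all of them hold after enlarging $Z$.
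\end{proof}

For normal schemes, realizations are also functorial for arbitrary homomorphisms of condensed fundamental groups:

\begin{prop}\label{prop: functorial}
Let $X$ be normal and connected, with function field $K$ and base point $\bar\eta=\Spec K^{\rm sep}$. Let $\gamma\colon\pic(X,\bar\eta)\to\pic(X',\bar x')$ be a homomorphism, with $X'$ Noetherian. For each finite $Z\subseteq X$ containing the generic point, there are a finite $Z'\subseteq X'$ and a homomorphism $\psi\colon\pi_1(X_Z)\to\pi_1(X'_{Z'})$ such that $\psi\lambda$ realizes $\gamma\alpha$ whenever $\lambda$ realizes $\alpha$.
\end{prop}

\begin{proof}
Let $\iota\colon G_K\to\pic(X,\bar\eta)$ be the canonical map. By Thm.~\ref{thm: realization}, $\gamma\iota$ is realized by a homomorphism $\rho\colon G_K\to\pi_1(X'_{Z'})$. Since the strict henselizations of $X$ are domains, $G_K$ acts transitively on the non-empty set of morphisms $\bar z\to\bar\eta$ in $\Gal(X)(*)$, for each geometric point $\bar z$. The stabilizer of such a morphism is an inertia group $I_z$, and $\iota$ is trivial on it. By Lem.~\ref{lem: unique}, we may assume that $\rho(I_z)=1$ for all $z\in Z$. As $\pi_1(X_Z)$ is the quotient of $G_K$ by the closed normal subgroup generated by these $I_z$, the map $\rho$ induces a homomorphism $\psi$.

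Let $q\colon S\to V$ and $w$ exhibit $\lambda$ as a realization of $\alpha$. By \ref{para: families}, after passing to a cover of $S$ we can choose a morphism $c_P\colon P\to\bar\eta$ for each vertex $P$ of $w$, taking the identity at both ends. Likewise, for each arrow $\phi\colon P\to P'$ of $w$ we can choose $g_\phi\colon S\to G_K$ with $c_{P'}\phi=g_\phi c_P$. Elementary moves supported in $Z$ transform $w$ into a product $g\colon S\to G_K$ of the $g_\phi^{\pm1}$. So $\iota g=\alpha q$, and $g$ lifts $\lambda q$. Hence $\psi\lambda q=\rho g$ realizes $\gamma\iota g=\gamma\alpha q$.
\end{proof}

\section{The rational point of a section}

\subsection*{Semi-local curves.}
The arithmetic input for Thm.~\ref{main A} is the following statement.

\begin{thm}[\cite{Lud20}, \cite{OAI26}]\label{thm: input}
Let $C$ be a smooth projective geometrically connected curve of genus $\geq2$ over a $p$-adic field $k$, and $Z\subseteq C$ a non-empty finite set. If $\pi_1(C_Z)\to G_k$ has a section, then $C(k)\neq\emptyset$.
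\end{thm}

Either reference suffices. L\"udtke proves the section conjecture for the localization of $C$ at a countable set of closed points. The main theorem of \cite{OAI26} says that even every section of $\pi_1(C)\to G_k$ comes from a rational point.

\begin{sect}\label{para: Kummer}
Let $R$ be a Noetherian semi-local $k$-algebra and $s$ a section of $\pi_1(\Spec R)\to G_k$. A \emph{neighbourhood} of $s$ is a connected finite \'etale cover given by an open subgroup containing $s(G_k)$. Pulling back Kummer torsors along $s$ defines a homomorphism
\[
\kappa\colon R^\times\longrightarrow\lim_nk^\times/k^{\times n}.
\]
The group $k^\times$ embeds into the target, and $\kappa(a)=a$ for $a\in k^\times$. For each $f\in R$, the element $f-a$ is a unit for all but finitely many $a\in k$. In particular, the $k$-algebra $R$ is generated by its units.
\end{sect}

The next lemma is the limit argument of Nakamura and Tamagawa (cf.~\cite{Sti12}).

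\begin{lem}\label{lem: line}
Let $Z\subseteq\mathbb A^1_k$ be finite and non-empty, and let $s$ be a section of $\pi_1(\PP^1_Z)\to G_k$. Then there is a point $t\in\PP^1(k)$ such that $\kappa(g)=g(t)$ for each unit $g$ on $\PP^1_Z$ without zero or pole at $t$.
\end{lem}

\begin{proof}
Let $g$ be a unit and let $c\in k^\times$ represent $\kappa(g)$ modulo $n$-th powers. Then one component of the cover $w^n=g/c$ is a neighbourhood of $s$. Taking $n=2$ and $g$ a separable polynomial of degree $6$, we see that the neighbourhoods $W$ whose smooth completion $\overline W$ has genus $\geq2$ are cofinal. By Thm.~\ref{thm: input}, the compact sets $\overline W(k)$ are non-empty, and so is their limit. Let $t\in\PP^1(k)$ be the image of an element of this limit. If $g$ has no zero or pole at $t$, evaluating $w$ at a rational point over $t$ shows that $g(t)/c$ is an $n$-th power. This holds for all $n$.
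\end{proof}

\subsection*{Semi-local schemes of any dimension.}

\begin{sect}\label{para: ev}
Let $(R,s)$ be as in \ref{para: Kummer}. An element $f\in R$ defines a map $\Spec R\to\PP^1_Z$, where $Z$ is the image of the set of closed points. By Lem.~\ref{lem: line}, there is a value $\ev(f)\in k\cup\{\infty\}$ with the following properties, in which $a$ runs through the elements of $k$ with $f-a\in R^\times$:
\begin{enumerate}[(a)]
\item If $\ev(f)\in k$, then $\kappa(f-a)=\ev(f)-a$ for $a\neq\ev(f)$.
\item If $\ev(f)=\infty$, then $\kappa(f-a)$ does not depend on $a$.
\end{enumerate}
Conversely, if $t\in k$ and $\kappa(f-a)=t-a$ for infinitely many $a$, then $\ev(f)=t$. So $\ev(f)$ is unique, and natural in $(R,s)$. Put
\[
R_s=\{f\in R\mid\ev(f)\neq\infty\}.
\]
\end{sect}

\begin{lem}\label{lem: ring}
The set $R_s$ is a $k$-subalgebra of $R$, and $\ev\colon R_s\to k$ is a homomorphism of $k$-algebras. If $h\in R^\times$ and $\ev(h)\neq0$, then $\ev(h^{-1})=\ev(h)^{-1}$, where $\infty^{-1}=0$.
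\end{lem}

\begin{proof}
Clearly $\ev(c)=c$ and $\ev(cf)=c\ev(f)$ for $c\in k$ and $f\in R_s$. Let $f,g\in R_s$ have values $t,u$. Fix $e\in k$ with $e\neq t+u$ and $f+g-e\in R^\times$. Write $e=a+b$. For all but finitely many $a$, the elements $f-a$ and $g-b$ are units, $a\neq t$ and $b\neq u$. Then
\[
h=\frac{f-a}{g-b}\qquad\text{and}\qquad h+1=\frac{f+g-e}{g-b}
\]
are units, and $\kappa(h)=(t-a)/(u-b)\neq-1$.

If $\ev(h)=\infty$, then $\kappa(h+1)=\kappa(h)$, and so $\kappa(f+g-e)=t-a$. If $\ev(h)=0$, then $\kappa(h+1)=1$, and so $\kappa(f+g-e)=u-b$. Since $\kappa(f+g-e)$ does not depend on $a$, each of these cases occurs for at most one $a$. For any other $a$ we have $\ev(h)=\kappa(h)$ and $\kappa(h+1)=\kappa(h)+1$, by \ref{para: ev}~(a). This gives
\[
\kappa(f+g-e)=t+u-e .
\]
As this holds for almost all $e$, we get $\ev(f+g)=t+u$.

Next, $\kappa(f^2-a^2)=\kappa(f-a)\kappa(f+a)=t^2-a^2$ for almost all $a$. So $\ev(f^2)=t^2$, and multiplicativity follows from $2fg=(f+g)^2-f^2-g^2$.

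Finally, let $h$ be a unit with $\ev(h)\neq0$. For almost all $a$, we get from (a) or (b) that
\[
\kappa(h^{-1}-a)=-a\,\kappa(h-a^{-1})/\kappa(h)=\ev(h)^{-1}-a.\qedhere
\]
\end{proof}

We say that a homomorphism $G_{k'}\to\pi_1(X_Z)$ over $G_k$ is \emph{induced by} $x\in X_Z(k')$ if it agrees with $x_*$ up to transport along a geometric path.

\begin{thm}\label{thm: semi-local}
Let $X$ be a projective $k$-scheme, $Z\subseteq X$ a finite set and $s\colon G_{k'}\to\pi_1(X_Z)$ a homomorphism over $G_k$. Then there is a unique $x\in X(k')$ which induces $s$ after enlarging $Z$. It suffices to add the image of $x$ to $Z$.
\end{thm}

We call $x$ the \emph{centre} of $s$.

\begin{proof}
Suppose that $x$ and $x'$ both induce $s$ on $X_{Z'}$. By Kummer theory, they agree on the units of $\mathcal O_{X,Z'}$. Hence $x=x'$.

For the existence, note that $X_Z\otimes_kk'$ is the semi-local scheme of $X\otimes_kk'$ at the preimage of $Z$. So we may assume $k'=k$. Let $R=\mathcal O_{X,Z}$. Embed $X$ into $\PP^n$ and choose coordinates $T_0,\dots,T_n$ which do not vanish at any point of $Z$. By Lem.~\ref{lem: ring}, the relation $T_i/T_j\in R_s$ is a total preorder on the indices. So there is a $j$ with $T_i/T_j\in R_s$ for all $i$. For any such $j$, the map $\ev$ defines a homomorphism to $k$ on the coordinate ring $A$ of $X\cap\{T_j\neq0\}$, i.e., a point
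\begin{equation}\label{eq: centre}
x=\bigl(\ev(T_0/T_j):\dots:\ev(T_n/T_j)\bigr)\in X(k).
\end{equation}
Now add $x$ to $Z$. Then $R$ is a localization of $A$ at elements which do not vanish at $x$. By Lem.~\ref{lem: ring}, we get $R_s=R$, and $\ev$ is the evaluation at $x$.

Let $\Spec B$ be a neighbourhood of $s$. Then $B$ is semi-local and $s$ is a section for $B$ as well. Suppose a unit $h\in B$ does not lie in $B_s$. Then $\ev(h^{-1})=0$. An equation of integral dependence for $h$ can be written as $1+a_1h^{-1}+\dots+a_dh^{-d}=0$ with $a_i\in R$. Applying $\ev$ gives $1=0$, a contradiction. Hence $B_s=B$, and $\ev$ is a rational point of $\Spec B$ over $x$. These points are compatible for varying $B$. So $x$ lifts to the pro-\'etale cover with fundamental group $s(G_k)$, which means that $x$ induces $s$.
\end{proof}

\subsection*{The retraction on points.}

\begin{defin}\label{def: r}
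Let $X$ be a projective $k$-scheme and $\sigma\colon G_{k'}\to\pic(X,\bar x)$ a homomorphism over $G_k$. Its realization (Thm.~\ref{thm: realization}) is a homomorphism over $G_k$ by \ref{para: formal}. We define $r(\sigma)\in X(k')$ as the centre of this realization. For a map $BG_{k'}\to\Pi(X)$ over $BG_k$, we define $r$ using the homomorphism from \ref{para: base points}.
\end{defin}

\begin{sect}\label{para: natural}
By \ref{para: formal} and the uniqueness statements in Thm.~\ref{thm: realization} and Thm.~\ref{thm: semi-local}, the point $r(\sigma)$ does not depend on any choices. For the same reason, $r$ is natural for morphisms of projective $k$-schemes and for $k$-embeddings of the fields $k'$. Naturality for $x\colon\Spec k'\to X$ shows that $r(\Pi(x))=x$.
\end{sect}

\begin{proof}[Proof of Thm.~\ref{main A}]
Clearly (i) implies (ii). As $X\otimes_k\bar k$ is connected and Noetherian, any two of its geometric points are joined by a zigzag. So (ii) implies (iii) by \ref{para: base points}. Def.~\ref{def: r} and \ref{para: natural} provide the map $r$, and in particular show that (iii) implies (i).

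A section $\sigma$ and its realization have the same image in $\pi_1(X,\bar x)$, so this image is the section of $r(\sigma)$. Conversely, the section of a rational point lifts to $\pic(X,\bar x)$.
\end{proof}

\begin{rem}\label{rem: number fields}
The proof of Thm.~\ref{main A} uses three properties of the field $k$ of characteristic $0$: the statement of Thm.~\ref{thm: input}, the compactness of $C(k)$ for curves of genus $\geq2$, and the injectivity of $k^\times\to\lim_nk^\times/k^{\times n}$. Number fields have the last two properties, the second by Faltings' theorem. Thus the section conjecture for curves over a number field would imply Thm.~\ref{main A} for all projective schemes over that field.
\end{rem}

\section{The morphism attached to a map of homotopy types}

Let $X$ be projective and let $\gamma\colon\Pi(Y)\to\Pi(X)$ be a map over $BG_k$. By \ref{para: natural}, we get a $G_k$-equivariant map
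\[
u_\gamma\colon Y(\bar k)\longrightarrow X(\bar k),\qquad y\longmapsto r(\gamma\circ\Pi(y)).
\]
We have to show that it is a morphism if $Y$ is a normal variety.

\subsection*{Maps to a curve.}

\begin{sect}\label{para: tangential}
Let $Y/k$ be a smooth geometrically connected variety of dimension $d$, and $y\in Y(k')$. The completed local ring $k'[[t_1,\dots,t_d]]$ of $Y\otimes_kk'$ at $y$ embeds into the field $M$ of $d$-fold iterated Puiseux series over $k'$. Since $G_M=G_{k'}$, we get a homomorphism $s_y\colon G_{k'}\to G_{k(Y)}$ over $G_k$. By \ref{para: base points}, the structural map $\Pi(\Spec k'[[t_1,\dots,t_d]])\to BG_{k'}$ is an equivalence. Hence the composition
\[
BG_{k'}\xrightarrow{\ s_y\ }BG_{k(Y)}\longrightarrow\Pi(Y)
\]
is homotopic to $\Pi(y)$ over $BG_k$.
\end{sect}

Fix a Fermat curve $C/k$ of degree $\geq4$ prime to $p$. It has good reduction and its canonical map is an embedding.

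\begin{prop}\label{prop: curve}
Let $Y/k$ be a smooth projective geometrically connected variety with a point $y_0\in Y(k)$. Let $\rho\colon G_{k(Y)}\to\pi_1(C)$ be a homomorphism over $G_k$. Suppose that for all $k'$ and $y\in Y(k')$, the homomorphism $\rho s_y$ is induced by a point $c(y)\in C(k')$. Then $c$ is given by a morphism $Y\to C$.
\end{prop}

\begin{proof}
Let $J$ be the Jacobian of $C$ and $A$ the Albanese variety of $Y$. Write $T(-)$ for the full Tate module. Push $\rho$ forward to the geometrically abelian quotient of $\pi_1(C)$, an extension of $G_k$ by $TJ$. The inertia group $\hat{\mathbb Z}(1)$ of a prime divisor of $Y$ maps to $TJ$, equivariantly for an open subgroup of $G_k$. This map is zero, because the source has weight $-2$ and the target has weight $-1$. Here we use the good reduction of $J$, and the crystalline Frobenius for the $p$-part. By purity of the branch locus, our homomorphism factors through $\pi_1(Y)$. It induces a $G_k$-linear map $\tau\colon TA\to TJ$.

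The difference of the sections of two points is given by the Kummer map $\delta$. Therefore
\[
\tau\bigl(\delta(y-y_0)\bigr)=\delta\bigl(c(y)-c(y_0)\bigr)\qquad\text{in }{\rm H}^1(k',TJ).
\]
The maps $\delta$ are injective over every $k'$, and the points $y-y_0$ generate $A(\bar k)$. So $\tau$ induces an equivariant homomorphism $\theta\colon A(\bar k)\to J(\bar k)$ with
\[
\theta(y-y_0)=c(y)-c(y_0).
\]

For an abelian variety $B/k'$, the rational $p$-adic Kummer map is the composition of the logarithm with the Bloch--Kato exponential
\[
\Lie B=D_{\rm dR}(V_pB)/{\rm Fil}^0\hookrightarrow{\rm H}^1(k',V_pB)
\]
(see \cite[Ex.~3.10.1 and 3.11]{BK90}). The exponential is natural in the representation. Thus $\tau$ induces a $k$-linear map $\lambda\colon\Lie A\to\Lie J$ with $\log\circ\,\theta=\lambda\circ\log$. On a small open subgroup of $A(k')$, the homomorphisms $\theta$ and $\exp\circ\lambda\circ\log$ differ by a homomorphism to the finite group $J(k')_{\rm tors}$. So they agree on a smaller open subgroup. It follows that $c\colon Y(k')\to C(k')$ is $k'$-analytic, and that $c^*\omega=\lambda^*\omega$, where
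\[
\lambda^*\colon{\rm H}^0(C,\Omega^1)\longrightarrow{\rm H}^0(Y,\Omega^1)
\]
is the transpose of $\lambda$.

Suppose $\lambda\neq0$. Let $\omega_1,\dots,\omega_g$ be a basis of ${\rm H}^0(C,\Omega^1)$. Choose a rational vector field $\partial$ on $Y$ such that the rational functions $F_i=\langle\lambda^*\omega_i,\partial\rangle$ are not all zero. Wherever $\partial$ is regular and some $F_i$ is non-zero, the canonical image of $c(y)$ is $(F_1(y):\dots:F_g(y))$. Hence $c$ agrees with a rational map $Y\dashrightarrow C$ on a dense open $U\subseteq Y$. This rational map is a morphism, since $Y$ is smooth and $C$ embeds into $J$. As $U(k')$ is dense in $Y(k')$ and $c$ is continuous, both maps agree everywhere.

Suppose $\lambda=0$. Then all $c(y)-c(y_0)$ are torsion points. A curve of genus $\geq2$ contains only finitely many torsion points of its Jacobian (see \cite{Ray83}). So $\theta$ has finite image. Since $A(\bar k)$ is divisible, $\theta=0$ and $c$ is constant.
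\end{proof}

\subsection*{The retraction on maps.}

\begin{proof}[Proof of Thm.~\ref{main B}]
We first show that $u_\gamma$ is given by a morphism. We may assume that $Y$ is affine. Let $L=k(Y)$. The composition $BG_L\to\Pi(Y)\to\Pi(X)$ induces a homomorphism $G_L\to\pic(X,\bar x)$. Let $\rho\colon G_L\to\pi_1(X_Z)$ realize it. Embed $X$ into $\PP^n$, with coordinates $T_0,\dots,T_n$ not vanishing at any point of $Z$. Each ratio $T_i/T_j$ defines a map $X_Z\to\PP^1_{Z_{ij}}$, where $Z_{ij}$ is the image of $Z$.

Choose a finite map $g\colon C\to\PP^1$. Composing with an automorphism of $\PP^1$, we may assume that it is \'etale over all $Z_{ij}$. Then for a suitable finite extension $L'/L$, each of the homomorphisms $G_{L'}\to\pi_1(\PP^1_{Z_{ij}})$ lands in the open subgroup $\pi_1(C_{g^{-1}Z_{ij}})$.

By resolution of singularities, there is a smooth projective variety $Y'$ with function field $L'$ and an open subscheme $Y'_0$ with a proper surjection $\pi\colon Y'_0\to Y$. Extending constants, we may assume that $Y'$ has a rational point over its field of constants $k_1\subseteq\bar k$. By Thm.~\ref{thm: semi-local}, the induced homomorphisms $G_{L'}\to\pi_1(C\otimes_kk_1)$ satisfy the hypothesis of Prop.~\ref{prop: curve} over $k_1$. Composing the resulting morphisms with $g$, we get morphisms
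\[
F_{ij}\colon Y'\longrightarrow\PP^1
\]
such that $F_{ij}(y)$ is the value $\ev(T_i/T_j)$ attached to $\rho s_y$, for each $\bar k$-point $y$ of $Y'/k_1$.

By the proof of Thm.~\ref{thm: semi-local}, the open sets $U_j=\bigcap_iF_{ij}^{-1}(\mathbb A^1)$ cover $Y'$. By \eqref{eq: centre}, the centre of $\rho s_y$ is $(F_{0j}(y):\dots:F_{nj}(y))$ for $y$ in $U_j$. So these centres are the values of a morphism $v\colon Y'\to X$. On the other hand, if $y$ lies in $Y'_0$, then $\rho s_y$ realizes the homomorphism attached to $\gamma\circ\Pi(\pi(y))$, by \ref{para: formal} and \ref{para: tangential}. Thus $v(y)=u_\gamma(\pi(y))$. By equivariance, this holds for all $\bar k$-points of the $k$-scheme $Y'_0$.

Let $\Gamma\subseteq Y\times_kX$ be the reduced image of $(\pi,v)$. It is closed, since $\pi$ is proper, and $\Gamma(\bar k)$ is the graph of $u_\gamma$. The projection $\Gamma\to Y$ is proper and bijective on $\bar k$-points. In characteristic $0$ it is therefore finite and birational. Since $Y$ is normal, it is an isomorphism.

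So $u_\gamma$ is given by a unique morphism $r(\gamma)\colon Y\to X$. By \ref{para: natural}, $r$ is natural and $r(\Pi(f))=f$ for every morphism $f$.

It remains to treat compositions. Let $X$ be a normal projective variety, $X'$ a projective scheme and $\gamma'\colon\Pi(X)\to\Pi(X')$ a map over $BG_k$. It suffices to show that
\[
r(\gamma'\circ h)=r(\gamma'\circ\Pi(x))
\]
for each $h\colon BG_{k'}\to\Pi(X)$ over $BG_k$, where $x=r(h)$. Use a geometric generic point $\bar\eta$ as base point, and let $\rho\colon G_{k'}\to\pi_1(X_Z)$ realize the homomorphism attached to $h$. For large $Z$, it is obtained from $x_*$ by transport along a geometric path in $X_Z$. This path is the monodromy of a zigzag, because $G_{k(X)}\to\pi_1(X_Z)$ is surjective. So $\rho$ also realizes the homomorphism attached to $\Pi(x)$. Let $\psi$ be given by Prop.~\ref{prop: functorial} for $\gamma'$. Then $\psi\rho$ realizes the homomorphisms attached to both $\gamma'\circ h$ and $\gamma'\circ\Pi(x)$, and both sides of the equation are its centre.

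In particular, $r$ sends mutually inverse equivalences to mutually inverse isomorphisms.
\end{proof}

\end{document}
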